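\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lem}{Lemma}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{coro}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lem]{Definition}
\newtheorem{example}[lem]{Example}
\newtheorem{rem}[lem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bV}{\mathbf{V}}

\begin{document}
\title{On integer division in optimal size and depth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the size and depth of Boolean circuits that divide $n$-bit integers. Reif and Tate matched the size of multiplication at the price of a factor $\log\log n$ in depth. We remove this factor. If multiplication has circuits of size $M(n)$ and depth $\Delta(n)$, where $\Delta(n)$ and $M(n)/(n\log^\delta n)$ are non-decreasing for some $\delta>0$, then division with remainder and the integer square root have circuits of size $O(M(n))$ and depth $O(\Delta(n))$. Unconditionally, we obtain size $O(n\log n)$ and depth $O(\log n)$.

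The main tool concerns polynomial expressions of slowly growing degree. We show that for $L$ up to a small power of $\log s$, a short expression of degree $L$ in $L$ integers of $s$ bits can be evaluated in the size of $O(L)$ multiplications of $s$-bit integers and in the depth of $O(1)$ of them.
\end{abstract}

\section{Introduction}

We consider Boolean circuits of bounded fan-in that perform arithmetic on $n$-bit integers. The multiplier of Sch\"onhage and Strassen~\cite{SS} has size $O(n\log n\log\log n)$ and depth $O(\log n)$. If $M(n)$ denotes the size of a multiplier of logarithmic depth, then Newton's iteration divides in size $O(M(n))$, but its depth is of order $\log^2n$.

Logarithmic depth for division was reached by Beame, Cook and Hoover~\cite{BCH}, with circuits of polynomial size. The size was lowered to $O(n^{1+\varepsilon})$ in~\cite{HL} and~\cite{SR}, and uniform versions were found in~\cite{CDL} and~\cite{HAB}. In the other direction, Reif and Tate~\cite{RT} kept the size $O(M(n))$ and lowered the depth to $O(\log n\log\log n)$. Each of the two lines of work is optimal in one measure, and together they leave the following problem.

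\smallskip
{\it Question:} Does division have circuits of size $O(M(n))$ and depth $O(\log n)$ at the same time?
\smallskip

We answer this in the affirmative, provided that $M(n)/(n\log^\delta n)$ is non-decreasing for some $\delta>0$. More generally, a multiplier with such a size bound and any depth yields a divider of the same size and depth up to constant factors, see Theorem~\ref{t:division}. The same holds for square roots (Theorem~\ref{t:sqrt}). The growth condition allows the bound $n\log n$ of Harvey and van der Hoeven~\cite{HH}, and also the recently announced bounds $n(\log n)^{1-\kappa}$ and $n(\log n)^{1/2+\varepsilon}$, see~\cite{OpenAI} and the account in~\cite{Tomar}. We use none of these multipliers. Our construction supplies its own, and so gives division in size $O(n\log n)$ and depth $O(\log n)$ without any hypothesis (Corollary~\ref{c:final}).

The proof has two parts. In Section~\ref{s:residues} we run Newton's iteration without rounding, modulo many small primes. This has logarithmic depth and a polylogarithmic overhead in size, so we can afford it for the first $n/(\log n)^{C}$ bits of the reciprocal. The harder task is to recover the remaining bits with no overhead at all. As in~\cite{RT}, we use iterations of high order, but we can afford only a bounded number of them. A step of unbounded order must therefore cost no more than a bounded number of multiplications. The same difficulty arises for power series, where the bounds of Bini and Pan~\cite{BP} retain an iterated logarithm. We resolve it in Theorem~\ref{t:expr}, by factoring a Fourier transform into an integer matrix, which is needed only at low precision, and a complex matrix, which is cheap even at high precision. The factorization combines polynomial transforms~\cite{Nuss} with local resampling~\cite{DR}, a combination introduced for multiplication in~\cite{HH}.

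\section{Circuits and fixed-point linear maps}

Gates have at most two inputs and unrestricted fan-out. Integers and dyadic rationals are written in binary with a sign, and $\log$ means $\log_2$. Input lengths are tacitly large, since finitely many lengths affect only the constants. We write $\UU_N$ for the group of complex $N$-th roots of unity, and $\|f\|_1$ for the sum of the moduli of the coefficients of a polynomial $f$. We need the following known facts; a general reference is~\cite{Weg}.

\begin{enumerate}
\item[(F1)] A sum of $r\le 2^m$ integers of $m$ bits can be computed in size $O(rm)$ and depth $O(\log(rm))$. Comparison, and isolation of the leading bit, take size $O(m)$ and depth $O(\log m)$.
\item[(F2)] Two integers of $m$ bits can be multiplied in size $O(m\log m\log\log m)$ and depth $O(\log m)$, see~\cite{SS}. The same bounds hold for reduction modulo a fixed integer of at most $m$ bits, whose reciprocal can be built into the circuit.
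\item[(F3)] The product of $m$ integers of $m$ bits can be computed in size $m^{O(1)}$ and depth $O(\log m)$, see~\cite{BCH}.
\item[(F4)] Let $p\geq\log N$. The product of a Toeplitz matrix with sides $O(N)$ and a vector, both with Gaussian integer entries of $O(p)$ bits, reduces to $O(1)$ simultaneous multiplications of $O(Np)$-bit integers. The reduction (Kronecker substitution) has size $O(Np)$ and depth $O(\log(Np))$.
\end{enumerate}

\begin{definition}\label{d:adm}
A pair of functions $(M,\Delta)$ is \emph{admissible} if
\begin{itemize}
\item for every $n\geq2$, two $n$-bit integers can be multiplied by a circuit of size at most $M(n)$ and depth at most $\Delta(n)$;
\item $\Delta$ is non-decreasing and $\Delta(n)\geq\log n$;
\item $M(n)/(n\log^\delta n)$ is non-decreasing for some $\delta\in(0,1]$.
\end{itemize}
\end{definition}

\begin{example}\label{ex:SS}
By (F2), the functions $M(n)=Cn\log n\,\log(2\log n)$ and $\Delta(n)=C\log n$ form an admissible pair with $\delta=1$ if $C$ is large enough.
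\end{example}

We fix an admissible pair, on which implied constants may depend, and put $\mu(n)=M(n)/n$. Then
\begin{equation}\label{eq:mu}
\mu(m)\leq\Big(\frac{\log m}{\log n}\Big)^{\delta}\mu(n)\quad(2\le m\le n),\qquad \log^\delta n=O(\mu(n))\,.
\end{equation}
Integers of $O(m)$ bits can be multiplied in size $O(M(m))$ and depth $O(\Delta(m))$, by cutting them into a bounded number of pieces.

\begin{definition}
A circuit \emph{applies} a fixed complex matrix $\bA$ \emph{with precision $p$} if, given a vector $v$ whose entries lie in $2^{-p}\Z[\mathrm{i}]$ and have modulus at most $2^p$, it returns a vector with entries in $2^{-p}\Z[\mathrm{i}]$ that differs from $\bA v$ by at most $2^{1-p}$ in each entry.
\end{definition}

If $\bA$ and $v$ are integral and $p\geq 3$, then rounding gives $\bA v$ exactly. A circuit for $\bA^T$ also serves for the conjugate transpose $\bA^*$. Let $\|\bA\|$ be the largest sum of the moduli of the entries in a row or in a column. This norm is submultiplicative, and $\|\bA^T\|=\|\bA\|$.

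\begin{lem}\label{l:compose}
Let $\bA=\bA_r\cdots\bA_1$, $\Lambda=\prod_i\max(1,\|\bA_i\|)$ and $p'\geq p+\log(r\Lambda)+2$. Applying the factors in turn with precision $p'$ and rounding the result applies $\bA$ with precision $p$.
\end{lem}

\begin{proof}
By induction, the error after $i$ factors is at most
\[
i\,2^{1-p'}\prod_{j\leq i}\max(1,\|\bA_j\|)\leq 2^{-p-1}\,,
\]
and the entries have modulus at most $2^p\Lambda+1\leq2^{p'}$. The last rounding adds at most $2^{-p}$.
\end{proof}

We call $p'$ the working precision. The next lemma is Bluestein's method~\cite{Blu}, in the form used in~\cite{HHL}.

\begin{lem}\label{l:dft}
Let $p\geq\log N$ and $Np=O(m)$. Let $\bA$ be the matrix that evaluates polynomials of degree less than $N$ on a coset $\xi\UU_N$, $|\xi|=1$. Then $\bA$, $\bA^{-1}$ and their transposes can be applied with precision $p$ in size $O(M(m))$ and depth $O(\Delta(m))$.
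\end{lem}

\begin{proof}
With $\theta=e^{\pi\mathrm{i}/N}$, the entries of $\bA$ are $(\xi\theta^{2a})^j=\theta^{a^2}\cdot\theta^{-(a-j)^2}\cdot\theta^{j^2}\xi^j$. Thus $\bA$ is a Toeplitz matrix between two diagonal matrices, and so is $\bA^{-1}=N^{-1}\bA^*$. Round the entries of the factors to $O(p)$ bits and use (F4) and Lemma~\ref{l:compose}.
\end{proof}

If a polynomial is known at slightly more points than its degree requires, it can be moved to another coset without a Fourier transform. Resampling of this kind is done with Gaussian kernels in~\cite{DR,HH}. We use a polynomial kernel, which gives an exact identity.

\begin{lem}\label{l:resample}
Let $a\geq2$, $c\geq1$, $h\geq 1$ and $p\geq1+\log(ach)$ be integers, and let $|\xi|=|\xi'|=1$. There is a $ch\times ah$ matrix $\bK$, with entries of modulus at most $1$, which maps the values on $\xi\UU_{ah}$ of any polynomial of degree less than $(a-1)h$ to its values on $\xi'\UU_{ch}$. Both $\bK$ and $\bK^T$ can be applied with precision $p$ in size $O(achp\log^2p)$ and depth $O(\log(acp))$.
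\end{lem}

\begin{proof}
Put $d=3p+2$, $b=\max(1,\lfloor h/d\rfloor)$ and $g=d(b-1)$, so that $g\leq h$ and $h/b\leq2d$. Define
\[
W(z)=\frac1b\sum_{j=0}^{b-1}z^j,\qquad
K(z)=\frac{z^{-g}W(z)^d}{ah}\sum_{j=0}^{ah-1}z^j=\frac1{ah}\sum_l\kappa_lz^l\,.
\]
The polynomial $W^d$ has degree $g$ and its coefficients sum to $1$. Hence $\kappa_l=1$ for $0\leq l<ah-g$, and $\kappa_l=0$ unless $-g\leq l<ah$. If $0\leq j<(a-1)h$, the only $l\equiv j \pmod{ah}$ with $\kappa_l\neq0$ is therefore $l=j$, and
\[
\sum_{\omega\in\xi\UU_{ah}}K(z/\omega)\,\omega^j=z^j\,.
\]
So the matrix $\bK=(K(z/\omega))$, indexed by $z\in\xi'\UU_{ch}$ and $\omega\in\xi\UU_{ah}$, acts as required. On the unit circle, $|K|\leq|W|^d\leq1$.

If $\alpha$ is at distance at least $1/b$ from $\Z$, then $|W(e^{2\pi\mathrm{i}\alpha})|\leq1/(b|\sin\pi\alpha|)\leq\frac12$. Replace the corresponding entries of $\bK$ by zero, and round the others to $2^{-d}\Z[\mathrm{i}]$. Each entry moves by at most $2^{-d}$. For an input $v$ with entries bounded by $2^p$, the entries of $\bK v$ or $\bK^Tv$ move by at most $2^{2p-d}=2^{-p-2}$.

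Split the two index sets into cosets of $\UU_h$. The modified matrix falls into $ac$ circulant blocks of side $h$. Each block is supported on $\nu=\min(h,4d+1)$ cyclically consecutive diagonals. Any $\nu$ consecutive entries of the product of a block and a vector form a Toeplitz product with sides $O(\nu)$. By (F4) and (F2), they cost size $O(\nu p\log^2p)$ and depth $O(\log p)$. A whole block thus costs size $O(hp\log^2p)$. It remains to add the contributions of the blocks and to round.
\end{proof}

The matrix $\bK$ depends on $p$, but the bound on its entries does not. When using Lemma~\ref{l:compose}, we may therefore choose the working precision first and the matrices afterwards.

\section{Newton's iteration in residue arithmetic}\label{s:residues}

In this section polylogarithmic factors in size do not matter, and all multiplications use (F2). We first convert between binary and residue notation. The conversion follows the product tree of~\cite{BM} and its transpose, the scaled remainder tree of~\cite{BLS,Ber}. Lemma~\ref{l:resample} lets us pass between levels of the tree in very small depth.

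\begin{prop}\label{p:crt}
For every $m$ there is a set of $O(m\log m)$ primes $q$, each of $O(\log m)$ bits, such that the map $X\mapsto(X\bmod q)_q$ is injective on the integers with $|X|<2^m$. This map and its inverse can be computed in size $m(\log m)^{O(1)}$ and depth $O(\log m)$.
\end{prop}

\begin{proof}
Let $b=\lceil\log m\rceil$, and let $N=b^\ell$ be the least power of $b$ with $N\geq m+2$. Then $\ell=O(\log m/\log\log m)$. Take the first $N$ primes. Their product $Q$ is at least $2^{m+2}$. Let $\beta$ be the least power of two exceeding all of them, so that $N<\beta\leq m^{O(1)}$.

Place the primes at the leaves of a complete $b$-ary tree, and let $Q_v$ be the product of the primes below a node $v$. If $v$ has height $i$ and parent $u$, let $C_v(t)$ be the polynomial whose coefficients are the base-$\beta$ digits of $Q_u/Q_v$. Then $\deg C_v<(b-1)b^i$ and $\|C_v\|_1\leq\beta^2$. Let $\Pi_q$ be the product of the $\ell$ polynomials $C_v$ on the path from the leaf $q$ to the root. We have
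\[
\Pi_q(\beta)=Q/q,\qquad\deg\Pi_q<N,\qquad\|\Pi_q\|_1\leq\beta^{2\ell}\,.
\]
Let $\bT$ be the $N\times N$ integer matrix whose columns are the coefficient vectors of the $\Pi_q$.

We claim that $\bT$ and $\bT^T$ can be applied exactly, within the stated bounds, to integer vectors with entries in $[0,\beta)$. Given $(r_q)$, put $P_q=r_q$ at the leaves and $P_u=\sum_vC_vP_v$ at an inner node, the sum running over its children. The polynomial at the root is $\sum_qr_q\Pi_q$. At height $i$ we have $\deg P_v<b^i$, and we represent $P_v$ by its values on $\UU_{2b^i}$. To go up one level, use Lemma~\ref{l:resample} with $a=2$, $c=2b$, $h=b^i$, multiply pointwise by the fixed values of $C_v$, and add over the children. At the root, interpolate by Lemma~\ref{l:dft}.

This writes $\bT$ as a product of $O(\ell)$ matrices of norm $m^{O(1)}$, so a working precision $O(\log^2m)$ suffices. Every factor and its transpose costs size $m(\log m)^{O(1)}$. The interpolation has depth $O(\log m)$, and every other factor has depth $O(\log\log m)$. The claim follows.

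To recover $X$ from its residues, put $r_q=X(Q/q)^{-1}\bmod q$. Then $\sum_qr_q\Pi_q(\beta)\equiv X\pmod Q$. The entries of $\bT r$ have $O(\ell)$ digits in base $\beta$, so evaluation at $\beta$ amounts to adding $O(\ell)$ integers. Finally take the residue modulo $Q$ of least absolute value.

To compute the residues, we may assume $0\leq X<Q$. Put $g=2\ell+2$. One multiplication by a constant gives digits $0\leq y_i<\beta$ with
\[
y=\sum_{i=0}^{N+g-1}y_i\beta^{-i-1},\qquad 0\leq X/Q-y<2\beta^{-N-g}\,.
\]
Put $y_i=0$ for larger $i$, and let $(c_{q,j})_q=\bT^T(y_j,\dots,y_{j+N-1})$ for $j\geq0$. Expanding the product shows that
\[
y\,\Pi_q(\beta)\equiv\sum_{j\geq0}c_{q,j}\beta^{-j-1}\pmod 1,\qquad 0\leq c_{q,j}\leq\beta^{2\ell+1}\,.
\]
The terms with $j\geq g$ contribute at most $2\beta^{-2}$, and $|X/q-y\Pi_q(\beta)|\leq2\beta^{-2}$. Hence $q\sum_{j<g}c_{q,j}\beta^{-j-1}$ lies within $4/\beta<\frac12$ of an integer congruent to $X$ modulo $q$. So the residues are obtained from $g$ simultaneous applications of $\bT^T$, followed for each $q$ by a sum, a product, a rounding and a reduction of numbers of $O(\log^2m)$ bits.
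\end{proof}

The use of residues to shorten a long product goes back to~\cite{BCH}. We use them to shorten a long iteration.

\begin{lem}\label{l:iterate}
Let $J=O(\log m)$. Let $\Psi_1,\dots,\Psi_J:\Z^2\to\Z^2$ be pairs of quadratic forms, given as input by their integer coefficients. Suppose that these coefficients and both entries of $\Psi_J\circ\dots\circ\Psi_1(1,1)$ have absolute value less than $2^m$. Then these two entries can be computed in size $m(\log m)^{O(1)}$ and depth $O(\log m)$.
\end{lem}

\begin{proof}
By Proposition~\ref{p:crt}, it suffices to do the computation modulo one prime $q$ of $O(\log m)$ bits in size $(\log m)^{O(1)}$ and depth $O(\log m)$. Put $r=\lfloor\log\log m\rfloor$, and divide the maps into $\lceil J/r\rceil$ groups of at most $r$ consecutive ones. The composite of a group is a pair of binary forms of degree at most $\log m$. Its coefficients modulo $q$ are found by at most $r$ substitutions, each of polylogarithmic size and of depth $O(r)$. Doing this for all groups at once takes depth $O(r^2)$.

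Now evaluate the composites one after another, reducing modulo $q$ after each. A term of a composite is a product of at most $1+\log m$ residues. By (F1)--(F3), one evaluation has polylogarithmic size and depth $O(r)$. The total depth is $O(r^2+J)$.
\end{proof}

\begin{prop}\label{p:start}
Given a dyadic $x\in[\frac12,1)$, a dyadic $y$ with $|1-xy|<2^{-s}$ can be computed from the first $O(s)$ bits of $x$ in size $s(\log s)^{O(1)}$ and depth $O(\log s)$.
\end{prop}

\begin{proof}
Put $Z_j=2^{2^j+3}$, $X_j=\lfloor xZ_j\rfloor$ and $x_j=X_j/Z_j$. Let $y_0=1$ and $y_j=y_{j-1}(2-x_jy_{j-1})$. The errors $e_j=1-xy_j$ satisfy $|e_0|\leq\frac12$ and
\[
e_j=e_{j-1}^2-(x-x_j)\,xy_{j-1}^2\,.
\]
Suppose that $|e_{j-1}|\leq2^{-2^{j-1}}$. Then $xy_{j-1}^2=(1-e_{j-1})^2/x<8$, so $e_j$ is a difference of two numbers in $[0,2^{-2^j}]$. Thus $|e_j|\leq2^{-2^j}$ for all $j$, and we take $y=y_J$, where $J$ is least with $2^J>s$.

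We have $y_j=U_j/V_j$, where $U_0=V_0=1$ and
\[
U_j=U_{j-1}(2Z_jV_{j-1}-X_jU_{j-1}),\qquad V_j=Z_jV_{j-1}^2\,.
\]
The numbers $\lambda_j=\log\max(|U_j|,|V_j|)$ satisfy
\begin{equation}\label{eq:height}
\lambda_j\leq2\lambda_{j-1}+2^j+5\,,
\end{equation}
whence $\lambda_J=O(J2^J)$. Apply Lemma~\ref{l:iterate} with $m=O(s\log s)$. Since $V_J$ is a fixed power of two, $U_J$ gives the bits of $y$.
\end{proof}

\section{A factorization of the Fourier transform}\label{s:factor}

From now on only constant factors may be lost. Given $s$, put
\[
w=\lceil\log s\rceil,\qquad\beta=2^w,\qquad\sigma=\lceil(s+1)/w\rceil\,.
\]
An integer of absolute value at most $2^s$ has $\sigma$ digits in base $\beta$, and $\sigma w=O(s)$. Let $k$ be the power of two with
\[
(\log s)^{\delta/4}\leq k<2(\log s)^{\delta/4}\,.
\]
Let $A$ be the largest power of two with $A^{k+1}\leq\sigma$. For large $s$ we have $A>\log s>k\geq2$. Put $h=A/k$ and $B=(k-1)h$; then $A^k\leq4B^k$. Let $D$ be the least power of two with $DB^k\geq\sigma$, and put $S=DB^k$. We have $D\geq\sigma/A^k\geq A$ and $D<8\sigma/A^k<2^{k+4}A$. As $k^2=O(\log s)$, it follows that
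\begin{equation}\label{eq:sizes}
\sigma\leq S<2\sigma,\qquad DA^k<8\sigma,\qquad\log D=O(k^{-1}\log s)\,.
\end{equation}

Let $\cR=\Z[t]/(t^{2D}+1)$, identified with $\Z^{2D}$ through the basis $1,t,\dots,t^{2D-1}$. The element $\tau=t^{4D/A}$ satisfies $\tau^{A/2}=-1$. For a family $F=(F_j)$ in $\cR$, indexed by $j\in\{0,\dots,B-1\}^k$, define
\[
(\bN F)_a=\sum_j\tau^{a\cdot j}F_j,\qquad a\in\{0,\dots,A-1\}^k\,.
\]
This is a polynomial transform in the sense of~\cite{Nuss}. We regard $\bN$ as an integer matrix, which also acts on complex vectors. Multiplication by $\tau$ is a signed permutation of the basis. Therefore
\begin{equation}\label{eq:transpose}
(\bN^Tz)_j=\sum_a\tau^{-a\cdot j}z_a,\qquad\|\bN\|\leq A^k\leq\beta\,.
\end{equation}
In particular, $\bN^T$ is $\cR$-linear.

We identify $F$ with the polynomial $\sum_jF_j(t_0)t_1^{j_1}\cdots t_k^{j_k}$, of degree less than $2D$ in $t_0$ and less than $B$ in each other variable. Let $\Omega$ be the set of roots of $t^{2D}+1$, a coset of $\UU_{2D}$. For $\zeta\in\Omega$, the number $\rho=\zeta^{4D/A}$ generates $\UU_A$, and
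\[
(\bN F)_a(\zeta)=F(\zeta,\rho^{a_1},\dots,\rho^{a_k})\,.
\]
Let $\bV$ be the invertible matrix that evaluates each of the $A^k$ components on $\Omega$ and reorders the values accordingly. Then $\bV\bN F$ is the table of values of $F$ on $\Omega\times\UU_A^k$.

\begin{lem}\label{l:N}
The matrices $\bN$ and $\bN^T$ can be applied with precision $2w$ in size $O(M(s))$ and depth $O(\Delta(s))$.
\end{lem}

\begin{proof}
We factor $\bN$ in four steps.
\begin{enumerate}
\item The polynomial $F(t,t^{2D},t^{2DA},\dots,t^{2DA^{k-1}})$ has degree less than $2DA^k$, and its coefficients are those of $F$ with zeros inserted. Evaluate it on $\UU_{2DA^k}$. This gives the table of $F$ on the set defined by
\[
t_0^{2D}=t_1,\qquad t_i^A=t_{i+1}\quad(1\leq i<k),\qquad t_k^A=1\,.
\]
\item When the other coordinates are fixed, $t_0$ runs over a coset of $\UU_{2D}$. Interpolate in $t_0$ and evaluate on $\Omega$. The first condition is now replaced by $t_0\in\Omega$.
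\item For $i=1,\dots,k-1$ in turn, fix the coordinates other than $t_i$. Then $t_i$ runs over a coset of $\UU_A$. Replace this coset by $\UU_A$, using Lemma~\ref{l:resample} with $a=c=k$.
\item The table is now on $\Omega\times\UU_A^k$. Apply $\bV^{-1}$.
\end{enumerate}
The factors in step~3 have norm at most $A$. There are boundedly many others, each of norm $O(\sigma)$. The product of these bounds is $s^{O(1)}$, so a working precision $O(w)$ suffices.

Every table has $O(\sigma)$ entries. By Lemma~\ref{l:dft} and~\eqref{eq:mu}, steps 1, 2 and 4 have size $O(M(s))$ and depth $O(\Delta(s))$. Step~3 has size $O(k^2\sigma w\log^2w)=O(s\log^\delta s)=O(M(s))$ and depth $O(k\log w)=O(\log s)$. The transposed factors obey the same bounds.
\end{proof}

Let $\bP F$ be the polynomial obtained from $F$ by deleting all terms of degree at least $D$ in $t_0$ and substituting
\[
(t_0,t_1,\dots,t_k)=(t,t^D,t^{DB},\dots,t^{DB^{k-1}})\,.
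\]
The surviving monomials correspond bijectively to $1,t,\dots,t^{S-1}$. Thus $\bP$ is a coordinate projection, $\bP^T$ inserts zeros, and $\bP\bP^T$ is the identity. Put
\[
\gamma=\delta^2/20\,,
\]
and let $L$ be an integer with $2\leq L\leq(\log s)^\gamma$. Note that $L^5\leq k^\delta\leq k$. Let $\bF$ be the $LS\times S$ matrix that evaluates polynomials of degree less than $S$ on $\UU_{LS}$.

\begin{lem}\label{l:R}
Let $w\leq p=O(L^4w)$. There is a matrix $\bR$ with
\begin{equation}\label{eq:factor}
\bF\bP=\bR\bN
\end{equation}
and $\|\bR\|\leq s^{O(1)}$, the exponent being absolute, such that $\bR$ and $\bR^T$ can be applied with precision $p$ in depth $O(\Delta(s))$ and size
\begin{equation}\label{eq:Rcost}
O\big(L^5s\,(k^2\log^2w+k^{-\delta}\mu(s))\big)=O(M(s))\,.
\end{equation}
\end{lem}

\begin{proof}
Let $\bR$ be the product of the following steps, which we describe by their effect on $\bN F$.
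\begin{enumerate}
\item Apply $\bV$, obtaining the table of $F$ on $\Omega\times\UU_A^k$.
\item Replace the range $\UU_A$ of $t_k$ by $\UU_{LB}$, using Lemma~\ref{l:resample} with $a=k$ and $c=L(k-1)$.
\item For $i=k-1,\dots,1$ in turn, fix the coordinates other than $t_i$. Replace the range $\UU_A$ of $t_i$ by the solutions of $t_i^B=t_{i+1}$, using Lemma~\ref{l:resample} with $a=k$ and $c=k-1$.
\item For fixed $t_1,\dots,t_k$, interpolate in $t_0$ from $\Omega$, delete the upper $D$ coefficients, and evaluate at the solutions of $t_0^D=t_1$.
\end{enumerate}
The final points are $(t,t^D,\dots,t^{DB^{k-1}})$ with $t\in\UU_{LS}$, each occurring once, and the value obtained at such a point is $(\bP F)(t)$. This proves~\eqref{eq:factor}.

The norms of the factors have bounds whose product is $O(D^2LA^k)\leq s^{O(1)}$, so a working precision $O(p)$ suffices. Every table has $O(L\sigma)$ entries. Each of the $k$ resamplings costs size $O(kp\log^2p)$ per output entry. Together they have size $O(L\sigma pk^2\log^2w)$ and depth $O(k\log w)$. Steps 1 and 4 consist of $O(L\sigma/D)$ transforms of length $O(D)$, arranged in three layers. By Lemma~\ref{l:dft} they have size $O(L\sigma p\,\mu(Dp))$ and depth $O(\Delta(s))$. By~\eqref{eq:mu} and~\eqref{eq:sizes}, $\mu(Dp)=O(k^{-\delta}\mu(s))$.

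Since $L\sigma p=O(L^5s)$, we obtain the left side of~\eqref{eq:Rcost}. It is $O(M(s))$ because $L^5k^{-\delta}\leq1$ and $L^5k^2\log^2w\leq k^3\log^2w=O(\log^\delta s)$.
\end{proof}

\section{Polynomial expressions of small degree}

\begin{definition}
A polynomial $\Phi\in\Z[X_1,\dots,X_L]$ is \emph{$L$-bounded} if it is the last member of a sequence of at most $L^3$ polynomials such that
\begin{itemize}
\item each member is a variable, an integer, or the sum or product of two earlier members;
\item each member has total degree at most $L$ and norm $\|\cdot\|_1$ at most $2^L$.
\end{itemize}
\end{definition}

The product $X_1\cdots X_L$ is an example. A product tree evaluates it at $s$-bit integers with $\log L$ layers of multipliers, each layer handling $Ls$ bits. A single Fourier transform would avoid the layers, but its precision would have to grow by a factor $L$. The following theorem pays neither price.

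\begin{thm}\label{t:expr}
Let $2\leq L\leq(\log s)^\gamma$, and let $\Phi$ be $L$-bounded. The value of $\Phi$ at integers of absolute value at most $2^s$ can be computed in size $O(LM(s))$ and depth $O(\Delta(s))$. The implied constants do not depend on $L$ or $\Phi$.
\end{thm}

\begin{proof}
Write the inputs as $f_1(\beta),\dots,f_L(\beta)$, where each $f_i\in\Z[t]$ has degree less than $\sigma$ and coefficients of absolute value less than $\beta$. We must compute $g(\beta)$ for $g=\Phi(f_1,\dots,f_L)$. As $\|f_i\|_1\leq\beta^2$, we have
\[
\deg g<LS,\qquad\|g\|_1\leq H:=\beta^{3L}\,.
\]
The same bounds hold with any member of the defining sequence in place of $\Phi$. Put $p=C_0L^4w$, where $C_0$ is a large absolute constant, and take $\bR$ from Lemma~\ref{l:R}.

\smallskip
\emph{Evaluation.} By~\eqref{eq:factor}, $\bF f_i=\bR(\bN\bP^Tf_i)$. The vector in parentheses is integral, with entries of absolute value at most $\beta^2$. Lemma~\ref{l:N} and rounding give it exactly. Lemma~\ref{l:R} then gives the values of $f_i$ on $\UU_{LS}$ with error at most $2^{1-p}$. For all $i$ together, this has size $O(LM(s))$ and depth $O(\Delta(s))$.

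At each $\omega\in\UU_{LS}$, run through the defining sequence of $\Phi$, rounding to $2^{-p}\Z[\mathrm{i}]$ after each operation. If the errors so far are at most $\eta\in[2^{1-p},1]$, the next is at most $2H\eta+\eta^2+2^{-p}\leq4H\eta$. We thus obtain $g(\omega)$ with error at most $(4H)^{L^3}2^{1-p}\leq2^{-p/2}$. By (F2), this has size
\[
O(LS\cdot L^3p\log^2p)=O(L^8s\log^2w)=O(M(s))
\]
and depth $O(L^3\log w)=O(\log s)$.

\smallskip
\emph{Inversion.} Write $g=\sum_{i<L}t^{iS}g_i$ with $\deg g_i<S$. We treat all $i$ simultaneously and suppress $i$ from the notation for the moment. Fourier inversion gives
\[
g_i=\bF^*v,\qquad v=\big((LS)^{-1}\omega^{-iS}g(\omega)\big)_{\omega\in\UU_{LS}}\,.
\]
Put $G=\bP^Tg_i$. Taking conjugate transposes in~\eqref{eq:factor}, and using that $G$ and $\bN$ are real, we get
\[
G=\bN^Tu,\qquad u=\operatorname{Re}(\bR^*v)\,.
\]
Since $\|\bR\|\leq s^{O(1)}$, the entries of $u$ are bounded by $\beta^{O(L)}$. For the same reason, if $C_0$ is large enough, Lemma~\ref{l:R} yields a vector $\tilde u$ with entries in $\beta^{-2}\Z$ that differs from $u$ by at most $2\beta^{-2}$ in each entry. The entries of $\tilde u$ are too long for Lemma~\ref{l:N}, so we shorten them before applying $\bN^T$.

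\smallskip
\emph{Carrying.} Write $\tilde u=z+\theta$, where $z$ is integral and the entries of $\theta$ lie in $[0,1)$. Expand $z=\sum_\nu\beta^\nu z_\nu$ as a sum of $O(L)$ terms, where the $z_\nu$ are integral with entries of absolute value less than $\beta$. Regarding the $z_\nu$ as families of elements of $\cR$, put
\[
z'=\sum_\nu t^\nu z_\nu,\qquad G'=G+\bN^T(z'-z)\,.
\]
By (F1), $z'$ can be formed in size $O(Ls)=O(M(s))$ and depth $O(\log w)$. Its entries are $O(L\beta)$, so $z'+\theta$ is a valid input at precision $2w$. The vector $G'$ is integral, and
\[
\bN^T(z'+\theta)=G'+\bN^T(\tilde u-u)\,.
\]
By~\eqref{eq:transpose}, the entries of the last term have absolute value at most $2/\beta$. Hence Lemma~\ref{l:N}, applied to $z'+\theta$ and followed by rounding, gives $G'$ exactly. For all $i$ together, inversion and carrying have size $O(LM(s))$ and depth $O(\Delta(s))$.

\smallskip
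\emph{Reconstruction.} All components of $z'-z$ lie in the ideal $(t-\beta)\cR$. Since $\bN^T$ is $\cR$-linear, so do those of $G'-G$. Therefore
\[
G'_j(\beta)\equiv G_j(\beta)\pmod{\beta^{2D}+1}\,.
\]
By the definition of $\bP$, the polynomial $G_j$ has degree less than $D$. As $3L\leq D$, this gives $|G_j(\beta)|\leq H\beta^{D-1}<\beta^{2D}/2$. So $G_j(\beta)$ is the residue of $G'_j(\beta)$ of least absolute value. The coefficients of $G'_j$ have $O(1)$ digits in base $\beta$. Thus the evaluation at $\beta$ and the reduction take $O(1)$ additions and comparisons of $O(Dw)$-bit integers.

Restoring the index $i$, we have
\[
g(\beta)=\sum_{i,j}G_{i,j}(\beta)\,\beta^{D(j_1+j_2B+\dots+j_kB^{k-1}+iB^k)}\,.
\]
The exponents are distinct multiples of $D$, and each $G_{i,j}(\beta)$ has at most $2D$ digits. Separate the terms by their sign and by the parity of the multiple. Within each of the four classes the digits do not overlap. So $g(\beta)$ is a sum of four integers of $O(Ls)$ bits, and the reconstruction has size $O(Ls)$ and depth $O(\log s)$.
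\end{proof}

The case $L=2$ gives a multiplier with the size bound of~\cite{HH} and logarithmic depth.

\begin{coro}\label{c:mult}
For a suitable constant $C$, the pair $(Cn\log n,\,C\log n)$ is admissible.
\end{coro}

\begin{proof}
Run the preceding proof for $\Phi=X_1X_2$ with the pair of Example~\ref{ex:SS}. Then $k$ has order $(\log s)^{1/4}$. By the left side of~\eqref{eq:Rcost} and the other explicit bounds in that proof, everything except the calls to Lemma~\ref{l:N} has size $o(s\log s)$ and depth $O(\log s)$.

After scaling by $\beta^2$, those calls apply $\bN$ or $\bN^T$ to integer vectors with entries of $O(w)$ bits. Perform them exactly, by the radix-two fast Fourier transform over $\cR$ in each of the $k$ coordinates. There are $k\log A\leq\log s$ layers. Since powers of $\tau$ act as signed permutations, each layer forms $O(\sigma)$ signed sums of two integers. Write these integers in base $4$ with digits $-3,\dots,3$. In this notation, negation and addition have linear size and constant depth, and add at most one digit~\cite{Avi}. All numbers keep $O(w)$ digits, so a layer has size $O(s)$. Convert back to binary at the end. The total size is $O(s\log s)$ and the depth is $O(\log s)$.
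\end{proof}

\section{Division and square roots}

To turn Theorem~\ref{t:expr} into an iteration of high order, we must truncate a power series so that its exact value stays short.

\begin{example}
Let $Z=2^s$ and $e=e_1+e_2+e_3$, where $e_j=E_jZ^{-j-1}$ with integers $|E_j|<Z$. Both
\[
1+e+e^2+e^3\qquad\text{and}\qquad1+e_1+(e_2+e_1^2)+(e_3+2e_1e_2+e_1^3)
\]
approximate $1/(1-e)$ with error $O(Z^{-4})$. The first has $12s$ bits after the point and the second has $6s$. With $r$ pieces in place of three, the lengths are $r(r+1)s$ and $2rs$.
\end{example}

\begin{lem}\label{l:series}
Let $\varphi(x)=\sum_{\nu\geq0}c_\nu x^\nu$ be a fixed series with integer coefficients $|c_\nu|\leq4^\nu$, and let $1\leq r\leq(2\log s)^{\gamma/2}$ be an integer. Given a dyadic $e$ with $|e|<2^{-s}$, one can compute a dyadic $\tilde\varphi$ of $O(rs)$ bits with
\[
|\tilde\varphi-\varphi(e)|\leq2^{-rs-2}
\]
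in size $O(rM(s))$ and depth $O(\Delta(s))$.
\end{lem}

\begin{proof}
In variables $Z,E_1,\dots,E_r,u$, put
\[
\Gamma=\sum_{j=1}^rE_jZ^{j-1}u^j,\qquad\varphi(\Gamma)=\sum_{i\geq0}H_iu^i,\qquad\Phi=\sum_{i=0}^rZ^{2(r-i)}H_i\,.
\]
Each $H_i$ is homogeneous of degree $i$ in $Z,E_1,\dots,E_r$. An integer $i$ has at most $2^i$ compositions, so $\|H_i\|_1\leq8^i$. Computing $\Gamma,\Gamma^2,\dots,\Gamma^r$ modulo $u^{r+1}$, and then $\Phi$, takes $O(r^3)$ operations. All intermediate polynomials have degree at most $2r$ and norm at most $8^{r+1}$. Thus $\Phi$ is $L$-bounded for some $L=O(r)$, and $L\leq(\log s)^\gamma$ for large $s$.

Now set $Z=2^s$, and truncate $e$ towards zero to $\tilde e=\sum_{j=1}^rE_jZ^{-j-1}$, with integers $|E_j|<Z$. Compute $\tilde\varphi=Z^{-2r}\Phi$ by Theorem~\ref{t:expr}. At $u=Z^{-2}$ we have $\Gamma=\tilde e$ and $|H_iu^i|\leq(8/Z)^i$, and the expansion converges absolutely. Hence $|\tilde\varphi-\varphi(\tilde e)|\leq2(8/Z)^{r+1}$. Since $|\varphi'|\leq16$ on $[-\frac18,\frac18]$, also $|\varphi(\tilde e)-\varphi(e)|\leq16Z^{-r-1}$. For large $s$, the sum of the two bounds is at most $Z^{-r}/4$.
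\end{proof}

\begin{thm}\label{t:division}
Let $(M,\Delta)$ be admissible. The quotient and the remainder of two $n$-bit integers can be computed by a circuit of size $O(M(n))$ and depth $O(\Delta(n))$.
\end{thm}

\begin{proof}
Let $a\geq0$ and $b\geq1$ be the inputs, and let $2^{\nu-1}\leq b<2^\nu$. The bits of $2^{-\nu}$ are found by isolating the leading bit of $b$ and reversing the wires. One multiplication then gives $x=2^{-\nu}b\in[\frac12,1)$.

Let $C$ be a constant such that the size in Proposition~\ref{p:start} is $O(s\log^Cs)$. Put $r=\lfloor(\log n)^{\gamma/2}\rfloor$. Fix an integer $I>2C/\gamma$, so that $r^I\geq\log^Cn$ for large $n$, and set
\[
s_i=\big\lceil(n+2)/r^{I-i}\big\rceil\qquad(0\leq i\leq I)\,.
\]
For $i<I$ we have $\sqrt n\leq s_i\leq n$ and $s_{i+1}\leq rs_i=O(n)$. We compute dyadic numbers $y_i$ of $O(n)$ bits with $|1-xy_i|<2^{-s_i}$.

Proposition~\ref{p:start} gives $y_0$ in size $O(n)$ and depth $O(\log n)$. Given $y_i$, compute $e=1-xy_i$ exactly. Apply Lemma~\ref{l:series} with $s=s_i$ and $\varphi(e)=1/(1-e)$, and put $y_{i+1}=y_i\tilde\varphi$. Then
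\[
|1-xy_{i+1}|=|1-e|\,|\varphi(e)-\tilde\varphi|<2^{-rs_i}\leq2^{-s_{i+1}}\,.
\]
The step adds $O(n)$ bits to the length. It has depth $O(\Delta(n))$ and size
\[
O\big(M(n)+rs_i\,\mu(s_i)\big)=O(M(n))\,.
\]
The number $I$ of steps does not depend on $n$.

Finally, $2^{-\nu}ay_I=(a/b)\,xy_I$ differs from $a/b$ by less than $\frac14$. Its integer part $q$ is within $1$ of $\lfloor a/b\rfloor$. Computing $a-qb$ and comparing it with $0$ and $b$ gives the quotient and the remainder.
\end{proof}

\begin{thm}\label{t:sqrt}
Let $(M,\Delta)$ be admissible. For an $n$-bit integer $a\geq0$, the number $\lfloor\sqrt a\rfloor$ can be computed by a circuit of size $O(M(n))$ and depth $O(\Delta(n))$.
\end{thm}

\begin{proof}
Assume $a\geq1$, and normalize as before to $x=4^{-\nu}a\in[\frac14,1)$. We first show that a dyadic $y>0$ with $|1-xy^2|<2^{-s}$ can be found within the bounds of Proposition~\ref{p:start}.

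Put $Z_j=2^{2^j+3}$, $X_j=\lfloor xZ_j\rfloor+1$, $U_0=V_0=1$ and
\[
U_j=Z_jU_{j-1}^2+X_jV_{j-1}^2,\qquad V_j=2Z_jU_{j-1}V_{j-1}\,.
\]
The errors $\varepsilon_j=U_j/V_j-\sqrt x$ satisfy
\[
\varepsilon_j=\frac{\varepsilon_{j-1}^2+(X_j/Z_j-x)}{2U_{j-1}/V_{j-1}}\,.
\]
They are positive, so the denominator is at least $1$. We have $\varepsilon_1<\frac14$, and by induction $\varepsilon_j\leq2^{-2^{j-1}-1}$ for $j\geq1$. Take the least $J$ with $2^{J-1}\geq s+3$. Then $0<x^{-1/2}-V_J/U_J\leq4\varepsilon_J\leq2^{-s-2}$.

The bound~\eqref{eq:height} holds again, so Lemma~\ref{l:iterate} computes $U_J$ and $V_J$. Theorem~\ref{t:division}, for the pair of Example~\ref{ex:SS}, computes the truncation $y$ of $V_J/U_J$ to $s+3$ bits after the point. Both have size $s(\log s)^{O(1)}$ and depth $O(\log s)$. Now $0<x^{-1/2}-y<2^{-s-1}$, which gives $0<1-xy^2<2^{-s}$.

Continue as in the proof of Theorem~\ref{t:division}, with
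\[
e=\frac{1-xy_i^2}4,\qquad\varphi(e)=(1-4e)^{-1/2}=\sum_{j\geq0}\binom{2j}{j}e^j,\qquad y_{i+1}=y_i\tilde\varphi\,.
\]
Then $y_{i+1}>0$ and $xy_{i+1}^2=(\tilde\varphi/\varphi(e))^2$. As $\varphi(e)=1+O(2^{-s_i})$, we get $|1-xy_{i+1}^2|<2^{-rs_i}$. At the end, $2^{-\nu}ay_I=\sqrt a\,\sqrt x\,y_I$ differs from $\sqrt a$ by less than $\frac14$. A bounded number of squarings and comparisons determine $\lfloor\sqrt a\rfloor$.
\end{proof}

\begin{coro}\label{c:final}
Division with remainder and the integer square root of $n$-bit integers have circuits of size $O(n\log n)$ and depth $O(\log n)$.
\end{coro}

\begin{proof}
Use the pair of Corollary~\ref{c:mult} in Theorems~\ref{t:division} and~\ref{t:sqrt}.
\end{proof}

\begin{rem}
Theorem~\ref{t:division} has a classical converse. For $0\leq a<2^n$ and $Z=2^{4n}$, we have $\lfloor Z^3/(Z-a)\rfloor=Z^2+aZ+a^2$. Moreover $4ab=(a+b)^2-(a-b)^2$. So a multiplication reduces to two simultaneous divisions of $O(n)$-bit integers, with extra size $O(n)$ and depth $O(\log n)$. Any asymptotically better divider would thus give a better multiplier.
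\end{rem}

\section{Comments}

The constants built into our circuits are small primes, products and reciprocals of these, binomial coefficients, and approximate values of explicit polynomials at roots of unity. The circuits can therefore be constructed in polynomial time whenever the given multipliers can, and in particular in Corollary~\ref{c:final}. The circuits of Reif and Tate~\cite{RT} are uniform in logarithmic space. We have not examined whether ours are.

The growth condition in Definition~\ref{d:adm} enters only through~\eqref{eq:mu}. It makes transforms of length $s^{O(1/k)}$ cheaper per bit than transforms of length $s$, and it absorbs the cost of the local operations. It is stronger than the usual assumption that $M(n)/n$ is non-decreasing. If multiplication turned out to have circuits of size $n(\log n)^{o(1)}$ and logarithmic depth, our argument would give division in logarithmic depth only with size $O(n\log^\varepsilon n)$ for every $\varepsilon>0$.

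Lemma~\ref{l:series} applies to many functions besides the two we needed. The starting approximation is more special. In Proposition~\ref{p:start} and in Theorem~\ref{t:sqrt}, the degree of the iteration equals its order of convergence, so the unrounded iterates exceed the target length only by a logarithmic factor. We know no such iteration for the exponential or the logarithm, and we do not know whether these functions have circuits of logarithmic depth and size $n(\log n)^{O(1)}$.

\end{document}
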